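\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\JC}{\mathcal{J}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\UB}{\mathbf{U}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HHH}{HHH}
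\DeclareMathOperator{\HY}{HY}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\DEnd}{DEnd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\im}{im}

\begin{document}

\begin{abstract}
Let $W$ be a Weyl group. We compute the triply graded Khovanov-Rozansky homology of every positive power of the full twist in the braid group of $W$. It is supported in even homological degrees, and is described by an explicit ideal attached to the root system. We deduce that the stable homology, which is the derived endomorphism ring of the categorified symmetrizer of $W$, is a free graded commutative algebra on generators determined by the degrees of $W$. We also prove evenness for the powers of a Coxeter braid prime to the Coxeter number, and obtain positive two-variable refinements of the rational Catalan numbers of $W$. The proof is uniform in $W$. It uses the irregular Riemann-Hilbert correspondence to cut a space of Stokes data into cells.
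\end{abstract}

\title[Stokes data and torus links]{Stokes data and the homology of torus links in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The triply graded homology of torus links is the main meeting point of link homology with Hilbert schemes and rational Cherednik algebras \cite{GORS}. Its computation began with Hogancamp's theorem that the stable homology of the $(n,k)$ torus links is a free graded commutative algebra \cite{Hog}. The projectors built for that purpose led to recursions which compute the homology of all positive torus links, and show that it is supported in even homological degrees \cite{EH19,Mel,HM}. Evenness is what drives the applications, among them the diagonalization of the full twist \cite{EH18} and the comparison with the isospectral Hilbert scheme \cite{GH}.

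Soergel bimodules, Rouquier complexes and Hochschild cohomology are defined for any Weyl group, and so are torus braids: they are the powers of a Coxeter braid. The recursions, however, depend on the tower $S_1\subset S_2\subset\cdots$. In this paper we give a different argument, which works in every type.

Let $W$ be an irreducible Weyl group with rank $r$, degrees $d_1,\ldots,d_r$ and Coxeter number $h$. We use Soergel bimodules over the ring $R=\C[x_1,\ldots,x_r]$ of functions on the reflection representation $\ft$. For a braid $\beta$, let $F(\beta)$ be its Rouquier complex, normalized so that the term $R$ is in degree zero, and let $\HHH(F(\beta))$ be its triply graded homology. Let $c$ be the product of the standard generators of the braid group. The order does not matter up to conjugacy, and $\FT=F(c^h)$ is the full twist.

\begin{theorem}\label{thm-parity}
Let $d\geq 1$ be either divisible by $h$ or prime to $h$. Then $\HHH(F(c^d))$ is supported in even homological degrees.
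\end{theorem}

For powers of the full twist we determine the homology completely. Take the coordinates $x_i$ to be orthonormal, and let $\C[x,y,\theta]$ be the free graded commutative algebra on three copies of them, with $x_i,y_i$ even and $\theta_i$ odd. The degrees are
\[
\deg(x_i)=q^2,\qquad \deg(y_i)=q^{-2}t^2,\qquad \deg(\theta_i)=q^{-2}a,
\]
where $t$ is the homological degree and $a$ is the Hochschild degree. For a positive root $\alpha$, let $\fm_\alpha$ be the ideal generated by $\alpha(x)$, $\alpha(y)$ and $\alpha(\theta)$. Put
\[
\JC_k=\bigcap_{\alpha>0}\fm_\alpha^k,\qquad\qquad \delta=\prod_{\alpha>0}\alpha(y).
\]

\begin{theorem}\label{thm-FT}
Each $\JC_k$ is a free $\C[y]$-module, and there is an isomorphism of rings
\[
\bigoplus_{k\geq 0}\HHH(\FT^{\otimes k})\ \cong\ \bigoplus_{k\geq 0}\ \delta^{-k}\JC_k\otimes_{\C[y]}\C
\]
which preserves $k$ and the three gradings.
\end{theorem}

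Let $P_W$ be the categorified symmetrizer of $W$. This is the unital idempotent which kills every $B_s$ and whose unit map has cone built from nontrivial Bott-Samelson bimodules. It is the homotopy colimit of the powers of $\FT$.

\begin{theorem}\label{thm-stable}
There are isomorphisms of triply graded algebras
\[
\varinjlim_k\HHH(\FT^{\otimes k})\ \cong\ \DEnd(P_W)\ \cong\ \C[u_1,\ldots,u_r,\xi_1,\ldots,\xi_r],
\]
where $u_j$ is even of degree $q^{2d_j}t^{2-2d_j}$ and $\xi_j$ is odd of degree $q^{2d_j-4}t^{2-2d_j}a$.
\end{theorem}

For $W=S_n$ the degrees are $2,\ldots,n$, and this is the reduced form of the main theorem of \cite{Hog}, with complex coefficients. The coprime case of Theorem \ref{thm-parity} has the following consequence.

\begin{corollary}\label{cor-catalan}
If $d\geq 1$ is prime to $h$, then the Hochschild degree zero part of $\HHH(F(c^d))$ has dimension equal to the rational Catalan number $\prod_j (d+d_j-1)/d_j$. Its Poincar\'e polynomial in $q,t$ specializes at $t=1$ to $\prod_j(1-q^{2(d+d_j-1)})/(1-q^{2d_j})$, up to a power of $q$.
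\end{corollary}

\begin{example}
In type $B_2$, the quotient of $\C[x,y]$ by $\JC_1\cap\C[x,y]$ has dimension $\min(4,i+j+1)$ in bidegree $(i,j)$. Set $\bar q=q^2$ and $\bar t=q^{-2}t^2$. By Theorem \ref{thm-FT}, the Hochschild degree zero part of $\HHH(\FT)$ has Poincar\'e series
\[
1+\frac{\bar q}{\bar t}+\frac{\bar q^2}{\bar t^2}+\frac{1}{\bar t^3}\Big(\bar q+2\bar q^2+\frac{4\bar q^3}{1-\bar q}\Big)+\frac{\bar q^4}{\bar t^4(1-\bar q)^2}.
\]
\end{example}

\begin{remark}
Our proof needs a complex reductive group and coefficients of characteristic zero. We make no claim about non-crystallographic groups, about torsion, or about exponents with $1<\gcd(d,h)<h$. In the coprime case we prove evenness, but we do not give a formula for the full Poincar\'e polynomial.
\end{remark}

\subsection{The main idea}
The homology of a positive braid $\beta$ is controlled by the equivariant cohomology of a variety $Z(\beta)$. One would like to prove evenness by paving this variety with affine spaces. That is impossible in general, because its cohomology is not pure. However, evenness is a topological property, so a transcendental paving would do just as well.

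The surface $\{1+pp'\neq 0\}\subset\C^2$ shows what to expect. Its infinite cyclic cover is $\{1+pp'=e^{2\pi i\Lambda}\}$. The formulas
\[
\Lambda=bb',\qquad p=\frac{2\pi i\, e^{\pi i\Lambda}\,b}{\Gamma(1-\Lambda)},\qquad p'=\frac{b'}{\Gamma(1+\Lambda)}
\]
embed the $(b,b')$-plane in this cover, and the complement is a disjoint union of lines.

For a torus braid, $Z(\beta)$ parametrizes the Stokes data of differential equations on $\mathbb{P}^1$ with one irregular and one regular singular point. Once a logarithm of the formal monodromy is chosen, the Stokes data determine a principal bundle with a connection. We stratify by the isomorphism type of the bundle. The connections on a fixed bundle form an affine space, so every stratum has the cohomology of a cell. For the full twist this proves evenness only on an infinite abelian cover. We descend from the cover by induction on Levi subgroups, using the fact that the covering group and the torus have the same rank.

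\subsection{Relation to other work}
In type $A$, Theorem \ref{thm-parity} is contained in \cite{EH19,Mel,HM}. Theorem \ref{thm-FT} in type $A$ is due to Gorsky and Hogancamp \cite{GH}, who use both the recursions and Haiman's theorem \cite{Hai}. We use their $y$-ification, but of their computations we need only the case of two strands. Our passage from Theorem \ref{thm-FT} to Theorem \ref{thm-stable} follows the type $A$ argument of Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW}.

\textbf{Other types.} \c{C}ataltepe \cite{Cat} recently extended the recursion of \cite{Hog} to the symmetrizers of type $B$, and proved that their endomorphism rings are polynomial. This is the Hochschild degree zero part of Theorem \ref{thm-stable} in that type. Kivinen \cite{Kiv} identified a trigonometric version of $\JC_k\cap\C[x,y]$ with the equivariant homology of an affine Springer fiber, which gives the freeness of this part of $\JC_k$.

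\textbf{Geometry.} The material of \S\ref{sec-varieties} is due in substance to Webster-Williamson \cite{WW} and Trinh \cite{Tri}; we include a proof of the form that we need. Trinh introduced $Z(\beta)$ and proposed that it is related to affine Springer fibers by nonabelian Hodge theory. Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY} constructed the corresponding moduli spaces of connections and a Riemann-Hilbert map. Section \ref{sec-stokes} follows their point of view, and Lemma \ref{lemma-affine} is an analogue for connections of the paving of Goresky, Kottwitz and MacPherson \cite{GKM}.

\subsection{Outline of the paper}
In \S\ref{sec-varieties} we reduce evenness to a statement about $Z(\beta)$. Section \ref{sec-stokes} constructs the cells, and is the core of the paper. In \S\ref{sec-parity} we prove Theorem \ref{thm-parity} and Corollary \ref{cor-catalan}. In \S\ref{sec-FT} we prove Theorems \ref{thm-FT} and \ref{thm-stable}.

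\subsection{Notation}
Our gradings are those of \cite{Hog}. The shift $(1)$ raises $q$-degree, $B_s=R\otimes_{R^s}R(-1)$, and
\[
F_s=\big(B_s(1)\xrightarrow{\ b\ }\underline{R}\big),\qquad F_s\inv=\big(\underline{R}\xrightarrow{\ b^*\ }B_s(-1)\big).
\]
Here $b$ is multiplication, $b^*(1)=\frac12(\alpha_s\otimes 1+1\otimes\alpha_s)$, and the underlined terms have homological degree zero. We obtain $\HHH(C)$ by applying Hochschild cohomology $\HH$ to each term of $C$ and then taking homology.

Throughout, $G$ is a connected complex reductive group with Weyl group $W$, maximal torus $T$ of dimension $r$, and Borel subgroup $B\supset T$. We write $N$ for the number of positive roots, $w_\circ$ for the longest element, $\mathcal{B}$ for the flag variety, and $R_u(B')$ for the unipotent radical of $B'\in\mathcal{B}$. For a $G$-variety $Y$, put $H^*_{c,G}(Y)=H^*_G(\mathrm{pt},R\Gamma_c(Y,\C))$. We have $H^*_{c,G}(G\times^BY)=H^*_{c,T}(Y)$, and for a closed subgroup $S\subset T$ we have
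\begin{equation}\label{eq-induction}
H^i_{c,G}(G\times^SY)\cong H^{\,i-2N-\dim T/S}_{c,S}(Y).
\end{equation}

\section{Triply graded homology and braid varieties}\label{sec-varieties}

In this section we give a geometric criterion for the homology of a positive braid to be even.

\subsection{The varieties}
Fix a positive word $s_1\cdots s_\ell$ for a braid $\beta$. For $I\subset\{1,\ldots,\ell\}$, let $V_I\subset\mathcal{B}^{\ell+1}$ consist of the sequences $B_\bullet=(B_0,\ldots,B_\ell)$ such that $(B_{i-1},B_i)$ has relative position $1$ or $s_i$ for all $i$, and $B_{i-1}=B_i$ for $i\in I$. It is standard that $H^*_G(V_I)$ is the Bott-Samelson bimodule of the word with the letters in $I$ omitted, and that restriction is given by the maps $b$. Thus $F(\beta)$ is the total complex of the cube $I\mapsto H^*_G(V_I)$, with the $I$-th term in homological degree $|I|-\ell$. Put
\begin{align*}
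X_I&=\{(g,B_\bullet)\in G\times V_I\ :\ gB_0=B_\ell\},\\
Y_I&=\{(g,B_\bullet,B_\infty)\in X_I\times\mathcal{B}\ :\ g\in B_\infty\},\\
Z_I&=\{(g,B_\bullet,B_\infty)\in X_I\times\mathcal{B}\ :\ g\in R_u(B_\infty)\}.
\end{align*}
Let $Z(\beta)$ be the complement in $Z_\varnothing$ of the union of the $Z_{\{i\}}$. On $Z(\beta)$, the relative position of $(B_{i-1},B_i)$ is exactly $s_i$.

\begin{proposition}\label{prop-criterion}
Suppose that $H^i_{c,G}(Z(\beta))=0$ unless $i\equiv\ell\pmod 2$. Then $\HHH(F(\beta))$ is supported in even homological degrees.
\end{proposition}

\subsection{Proof of the criterion}
We use mixed Hodge structures. The \emph{defect} of the weight $k$ subquotient of $H^i_{c,G}(Y)$ is $i-k$. Let $\mathbb{H}_j(Y)$ be the sum of the subquotients of defect $j$. For example, $H_c^{2r-j}(T)\cong\Lambda^j\ft$ has defect $j$. In the spectral sequences below the differentials preserve weights, so a nonzero differential raises the defect by exactly one.

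\begin{lemma}\label{lemma-X}
We have $\HH^j(H^*_G(V_I))\cong\mathbb{H}_j(X_I)$, naturally in $I$.
\end{lemma}
\begin{proof}
The map $X_I\to V_I$ is an affine bundle followed by a $T$-torsor. The Chern classes of the torsor are the differences $x_i^L-x_i^R$ between the left and right actions of $R$. So the $E_2$ page of the Leray spectral sequence is the Koszul complex $H^*_G(V_I)\otimes\Lambda^\bullet\ft$ which computes Hochschild cohomology. Since $H^*_G(V_I)$ is pure, the term with $\Lambda^j\ft$ has defect $j$. The later differentials raise $j$ by at least two, hence vanish.
\end{proof}

\begin{lemma}\label{lemma-Y}
The cohomology $H^*_{c,G}(Z_I)$ is even and pure, and $\mathbb{H}_j(Y_I)\cong\Lambda^j\ft\otimes H^*_{c,G}(Z_I)$, naturally in $I$.
\end{lemma}
\begin{proof}
Write $Y_I=G\times^BY_I'$, where $Y_I'$ is the locus $B_\infty=B$. Let $p:Y'_I\to T$ be the reduction of $g$ modulo $R_u(B)$. Then $Z_I=G\times^Bp\inv(1)$.

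Stratify $Y_I'$ according to the Schubert cells which contain $B_0,\ldots,B_\ell$. Each nonempty stratum is an iterated affine bundle over $T$. Indeed, $B_0$ varies in a cell, and each subsequent $B_i$ varies in an affine line or a point. Once $B_\bullet$ and $p(g)$ are fixed, $g$ varies in a torsor for the stabilizer of $B_0$ in $R_u(B)$.

It follows that the equivariant direct image $R^ip_!\C$ is zero for odd $i$. For even $i$ it is an iterated extension of constant sheaves, and is pure of weight $i$. Pure local systems are semisimple, so it is the constant sheaf with fiber $H^i_{c,G}(Z_I)$. The Leray spectral sequence of $p$ has terms $H^{2r-j}_c(T)\otimes H^i_{c,G}(Z_I)$, of defect $j$. Its differentials lower $j$, hence vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-criterion}]
The maps $Y_I\to X_I$ are base changes of the Grothendieck-Springer map, which is a proper, generically finite surjection of smooth varieties. Its trace map exhibits $\mathbb{H}_j(X_I)$ as a direct summand of $\mathbb{H}_j(Y_I)$, naturally in $I$. By the two lemmas, the complex $\HH^j(F(\beta))$ is a direct summand of $\Lambda^j\ft\otimes E_1$, where
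\[
E_1^{p,i}=\bigoplus_{|I|=p}H^i_{c,G}(Z_I)
\]
is placed in homological degree $p-\ell$. This is the first page of the Mayer-Vietoris spectral sequence converging to $H^{p+i}_{c,G}(Z(\beta))$. By purity the spectral sequence degenerates at $E_2$, and only even $i$ occur. The hypothesis therefore forces $E_2^{p,i}=0$ when $p-\ell$ is odd.
\end{proof}

\section{Stokes data and cells}\label{sec-stokes}

In this section we identify $Z(\beta)$ with a space of Stokes data and decompose it into cells. We treat two cases together. In both, $d\geq 1$.
\begin{itemize}
\item[(F)] $G$ is semisimple, $m=1$, and $v_1=v_2=w_\circ$.
\item[(C)] $G$ is simple and adjoint of rank at least two, $m=h$, and $d$ is prime to $h$. The elements $v_1,v_2$ are the products of the simple reflections in the two classes of the bipartition of the Dynkin diagram.
\end{itemize}
Let $\beta$ be the positive braid $(v_1v_2)^d$, and let $w$ be its image in $W$. In case (F), $\beta$ is the $d$-th power of the full twist and $w=1$. In case (C), $\beta=c^d$. Here $w$ is again a Coxeter element, since generators of the same cyclic subgroup of a Weyl group are conjugate; in particular $\ft^w=0$.

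\subsection{Statement of the theorem}
Extend the sequence $v_j$ periodically to $j\in\Z$. Let $C_0$ be the dominant chamber, and let $C_j$ be the chambers such that $(C_{j-1},C_j)$ has relative position $v_j$. Any $m$ consecutive $v_j$ have product $w_\circ$, with lengths adding. Hence $C_{j+m}=-C_j$. Also $C_{j+2d}=wC_j$.

Put $\zeta=e^{2\pi i/m}$ and $\phi_j=j\pi/md$. There is a regular element $A\in\ft$ such that
\[
wA=\zeta^{-d}A,\qquad\text{and}\qquad -\operatorname{Im}(e^{-id\phi}A)\in C_j\quad\text{for }\phi_j<\phi<\phi_{j+1}.
\]
In case (F), take $A\in C_0$. In case (C), take $A$ so that this curve is a circle in the Coxeter plane \cite[\S 3.17]{Hum}.

Let $U_j$ be the unipotent group whose roots are those positive on $C_{j-1}$ and negative on $C_j$. These roots are positive on $C_{j-m},\ldots,C_{j-1}$. They are exactly the roots $\alpha$ for which $e^{-id\phi_j}\alpha(A)$ is real and negative. Fix a lift $\dot w\in N_G(T)$ of $w$, with $\dot w=1$ in case (F). Let $T$ act by conjugation on
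\[
Z=\{(u_1,\ldots,u_{2d},n,B_\infty)\in U_1\times\cdots\times U_{2d}\times\dot wT\times\mathcal{B}\ :\ u_1\cdots u_{2d}\,n\in R_u(B_\infty)\}.
\]

\begin{lemma}\label{lemma-coordinates}
We have $Z(\beta)\cong G\times^TZ$.
\end{lemma}
\begin{proof}
A gallery of reduced type is determined by its ends. So a point of $Z(\beta)$ is given by $g$, $B_\infty$, and flags $B_0,\ldots,B_{2d}=gB_0$ in successive relative positions $v_j$. Extend the sequence by $B_{j+2d}=gB_j$. Then $B_{j-m}$ and $B_j$ are opposite, and they determine the flags between them.

Let $\mathsf{B}_j\supset T$ be the Borel subgroup attached to $C_j$. Using $G$, we arrange that $B_i=\mathsf{B}_i$ for $-m\leq i\leq 0$. The remaining symmetry is $T$. The group $U_j$ fixes $\mathsf{B}_{j-m},\ldots,\mathsf{B}_{j-1}$, and acts simply transitively on the flags in position $v_j$ from $\mathsf{B}_{j-1}$. By induction on $j=1,\ldots,2d$, there are unique $u_j\in U_j$ such that
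\[
B_i=u_1\cdots u_j\mathsf{B}_i\qquad\text{for }j-m\leq i\leq j.
\]
The condition $gB_i=B_{i+2d}$ for $-m\leq i\leq 0$ says precisely that $g=u_1\cdots u_{2d}\,n$ with $n\in\dot wT$. Conversely, these formulas recover $g$ and the $B_i$ from any choice of the $u_j$ and $n$.
\end{proof}

Put $\mathbb{S}=U_1\times\cdots\times U_{2d}\times\ft^w$. For $\sigma=(u_1,\ldots,u_{2d},\Lambda)\in\mathbb{S}$, put
\[
n_\Lambda=\dot w\,e^{-2\pi i\Lambda},\qquad M(\sigma)=u_1\cdots u_{2d}\,n_\Lambda,
\]
and define the analytic space
\[
\Zt=\{(\sigma,B_\infty)\in\mathbb{S}\times\mathcal{B}\ :\ M(\sigma)\in R_u(B_\infty)\}.
\]
In case (F), $\Zt\to Z$ is a Galois covering whose group is the cocharacter lattice of $T$. In case (C), $T$ acts transitively on $\dot wT$ with finite stabilizer $T^w$, so $Z=T\times^{T^w}\Zt$.

\begin{theorem}\label{thm-cells}
The cohomology $H^*_c(\Zt)$ is supported in even degrees.
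\end{theorem}

\subsection{The classification of irregular singularities}
We recall the analytic input. To $\omega\in\g(\!(\tau)\!)$ we associate the equation $\tau\Phi'=\omega\Phi$ for a $G$-valued function $\Phi$. Gauge transformations act by $g\cdot\omega=\Ad_g\omega+\tau g'g\inv$. Let $K$ be the kernel of $G[[\tau]]\to G$, and put
\[
\omega_0=-dA\tau^{-d},\qquad \OC=\Ad_K\omega_0+\g[[\tau]],\qquad \mathsf{e}_\Lambda=\tau^\Lambda\exp(A\tau^{-d})\quad(\Lambda\in\ft).
\]
Thus $\mathsf{e}_\Lambda$ solves the equation of $\omega_0+\Lambda$. Solutions are regarded as functions on the universal cover of a punctured disc.

\begin{theorem}[see \cite{BV,Sib} for $GL_n$, and \cite{Bo02,Bo07,Bo14} for reductive groups]\label{thm-classical}\
\begin{enumerate}
\item Each $\omega\in\OC$ equals $\hat g\cdot(\omega_0+\Lambda)$ for a unique $(\hat g,\Lambda)\in K\times\ft$. Both $\Lambda$ and the coefficients of $\hat g$ depend algebraically on $\omega$.
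\item Suppose that $\omega$ converges. For each $j\in\Z$ there is a unique solution $\Phi_j$ such that $\Phi_j\mathsf{e}_\Lambda\inv$ is asymptotic to $\hat g$ on the sector $\phi_j-\frac{\pi}{2d}<\arg\tau<\phi_{j+1}+\frac{\pi}{2d}$. It varies holomorphically in holomorphic families. The Stokes factor $u_j=\Phi_{j-1}\inv\Phi_j$ lies in $U_j$.
\item Two convergent elements of $\OC$ have the same $\Lambda$ and the same Stokes factors if and only if they differ by a convergent element of $K$.
\end{enumerate}
\end{theorem}

We need a version of this in the coordinate $z=\tau^m$. In case (C), a theorem of Kostant \cite{Kos} says that $\dot w=\chi(\zeta)$ for some cocharacter $\chi$ conjugate to $\rho^\vee$. Let $H$ be the maximal torus centralizing $\chi$, and let $B^\pm\supset H$ be the Borel subgroups for which $\pm\chi$ is dominant. In case (F), put $\chi=0$, $H=T$, $B^+=B$, and let $B^-$ be the opposite Borel subgroup. Write $\mathfrak{n}^\pm$ for the nilradicals.

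Let $\UB\subset G[[z]]$ be the preimage of $R_u(B^+)$, let $\fu$ be its Lie algebra, and put $\fu^-=\mathfrak{n}^-+z\inv\g[z\inv]$. Grade $\g[z,z\inv]$ by giving each root space of $H$ its height and giving $z$ degree $h$. In case (F), $h$ may be any integer larger than all heights. Then $\fu$ is the completed positive part and $\fu^-$ is the negative part. Put
\[
\psi=\tfrac1m\Ad_{\tau^{-\chi}}\omega_0,\qquad
\fp=\begin{cases}\g[[z]]&\text{in case (F),}\\ \mathfrak{h}+\fu&\text{in case (C),}\end{cases}\qquad
\Omega=\Ad_{\UB}\psi+\fp.
\]
The element $\psi\in\g[z,z\inv]$ is regular semisimple, and homogeneous of some degree $-D<0$. The group $\UB$ acts on $\Omega$ by gauge transformations in the variable $z$. A superscript $\mathrm{an}$ will indicate convergent elements.

\begin{proposition}\label{prop-local}
There is a map $\St:\Omega^{\mathrm{an}}\to\mathbb{S}$, and for each $\omega\in\Omega^{\mathrm{an}}$ a solution $\Psi_\omega$ of $z\Psi'=\omega\Psi$, with the following properties.
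\begin{enumerate}
\item[(a)] $\Psi_\omega(z)=\Psi_\omega(e^{2\pi i}z)\,M(\St\omega)$, and $\Psi_{k\cdot\omega}=k\Psi_\omega$ for $k\in\UB^{\mathrm{an}}$.
\item[(b)] We have $\St\omega_1=\St\omega_2$ if and only if $\omega_2=k\cdot\omega_1$ for some $k\in\UB^{\mathrm{an}}$. This $k$ is unique, and its coefficients depend continuously on those of $\omega_1$ and $\omega_2$.
\item[(c)] $\St\omega$ and $\Psi_\omega$ vary holomorphically in holomorphic families.
\item[(d)] Near any point of $\mathbb{S}$ there is a holomorphic family $\omega_\sigma\in\Omega^{\mathrm{an}}$ with $\St\omega_\sigma=\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Define an automorphism $\gamma$ of order $m$ by $(\gamma g)(\tau)=\dot w\inv g(\zeta\tau)\dot w$. It fixes $\omega_0$. By uniqueness, $\omega\in\OC$ is fixed by $\gamma$ if and only if $\hat g\in K^\gamma$ and $\Lambda\in\ft^w$.

In case (C), conjugation by $\tau^{-\chi}$ identifies $K^\gamma$ with $\UB$ and $\g[[\tau]]^\gamma$ with $\fp$. Hence the substitution $\Psi=\tau^{-\chi}\Phi$ identifies $\OC^\gamma$ with $\Omega$. In case (F) we have $\UB=K\rtimes R_u(B)$, and $\Omega\cong R_u(B)\times\OC$ because $A$ is regular. So in both cases it suffices to work with $\OC^\gamma$ and $K^\gamma$.

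For convergent $\omega\in\OC^\gamma$, put $\St\omega=(u_1,\ldots,u_{2d},\Lambda)$ and $\Psi_\omega=\tau^{-\chi}\Phi_0$. The uniqueness of the $\Phi_j$ gives
\begin{equation}\label{eq-periodic}
\dot w\inv\,\Phi_{j+2d}(e^{2\pi i/m}\tau)\,n_\Lambda=\Phi_j(\tau),\qquad\text{hence}\qquad u_{j+2d}=n_\Lambda u_jn_\Lambda\inv.
\end{equation}
Since $\Phi_{2d}=\Phi_0u_1\cdots u_{2d}$, the first equation gives the monodromy in (a). The second shows that $\St\omega$ determines all of the Stokes factors. The rest of (a), (b) and (c) follows from Theorem \ref{thm-classical}.

For (d) we use Malgrange's gluing argument. Given $\sigma$, define $u_j$ for all $j$ by \eqref{eq-periodic}. Let $\varphi$ be a smooth function which rises from $0$ to $1$ in a very small neighborhood of $0\in\mathbb{R}$. On a narrow sector around $\arg\tau=\phi_j$, put
\[
\Theta_j=\mathsf{e}_\Lambda\exp\big(\varphi(\arg\tau-\phi_j)\log u_j\big)\,\mathsf{e}_\Lambda\inv.
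\]
By the definition of $U_j$, this tends to $1$ exponentially fast as $\tau\to0$, together with all derivatives. So the forms $\Theta_j\inv\bar\partial\Theta_j$, extended by zero, define a smooth $\g$-valued $(0,1)$-form $\eta$ on the disc. It is $\gamma$-invariant, holomorphic in $\sigma$, and vanishes to infinite order at $\tau=0$.

The form $\eta$ defines a $\gamma$-equivariant holomorphic $G$-bundle on the product of the disc with $\mathbb{S}$. Such a bundle has an equivariant trivialization near each fixed point. Thus, locally in $\sigma$ and on a smaller disc, there is a smooth $\gamma$-invariant function $g$, holomorphic in $\sigma$, with $g\inv\bar\partial g=\eta$ and $g|_{\tau=0}=1$. Its Taylor series at $\tau=0$ is an element $\hat g\in K^\gamma$.

Between the $j$-th and $(j+1)$-st narrow sectors, $\Phi_j:=g\,\mathsf{e}_\Lambda$ is holomorphic. On the $j$-th narrow sector $g\Theta_j\inv$ is holomorphic, so the $\Phi_j$ continue analytically and satisfy $\Phi_j=\Phi_{j-1}u_j$. Therefore $\omega_\sigma=\tau\Phi_j'\Phi_j\inv$ is independent of $j$ and single valued. It is asymptotic to $\hat g\cdot(\omega_0+\Lambda)$ in every direction, so it is a convergent element of $\OC^\gamma$. Finally, $\mathsf{e}_\Lambda u_j\mathsf{e}_\Lambda\inv$ is asymptotic to $1$ for $|\arg\tau-\phi_j|<\pi/2d$. So the $\Phi_j$ have the asymptotics required in Theorem \ref{thm-classical}(2), and $\St\omega_\sigma=\sigma$.
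\end{proof}

\subsection{Connections on a fixed bundle}
Represent each element of the extended affine Weyl group of $(G,H)$ by a loop $\lambda=z^\mu\dot v$, where $\mu$ is a cocharacter of $H$ and $\dot v\in N_G(H)$. Then $\lambda\cdot\fu^-=\mu+\Ad_\lambda\fu^-$. Put
\[
E_\lambda=\Omega\cap(\lambda\cdot\fu^-).
\]

\begin{lemma}\label{lemma-affine}
The variety $E_\lambda$ is either empty or an affine space.
\end{lemma}
\begin{proof}
Write $\g_i$ for the degree $i$ part of $\g[z,z\inv]$. In $\g(\!(z)\!)/\fp$, let $V$, $O$ and $L_\lambda$ be the images of $\bigoplus_{i>-D}\g_i$, of $\Ad_\UB\psi$, and of $\Ad_\lambda\fu^-$. Since $\mu\in\fp$, the variety $E_\lambda$ is the product of $O\cap L_\lambda$ with the finite dimensional vector space $\fp\cap\Ad_\lambda\fu^-$.

The set $O$ is an orbit of a unipotent group, so it is a smooth closed subvariety of $\psi+V$. The subspace $L_\lambda$ is graded, so it misses $\psi+V$ unless it contains $\psi$. Assume that it contains $\psi$. Let $\C^*$ act on $\g_i$ with weight $i+D$. This action preserves $O\cap L_\lambda$ and contracts it to $\psi$. A positively graded affine variety which is smooth at its vertex is an affine space. So it suffices to show that $O$ and $L_\lambda\cap(\psi+V)$ are transverse at $\psi$. This will follow from
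\[
[\g_{i+D},\psi]+(\g_i\cap\Ad_\lambda\fu^-)=\g_i\qquad\text{for }-D<i<0.
\]

Pair $\g_i$ with $\g_{-i}$ by the constant term of the Killing form, and suppose that $Y\in\g_{-i}$ is orthogonal to the left side. Then $Y$ commutes with $\psi$, so it is semisimple. Also $Y$ lies in $\fu\cap\Ad_\lambda(\mathfrak{h}+\fu^-)$. So every homogeneous invariant polynomial of positive degree takes a value at $Y$ in $z\C[[z]]\cap\C[z\inv]=0$. Thus $Y$ is nilpotent as well, and $Y=0$.
\end{proof}

\subsection{The stratification}
Let $\BB^-$ be the group of holomorphic maps $\mathbb{P}^1\smallsetminus\{0\}\to G$ whose value at $\infty$ lies in $B^-$. We use the Birkhoff decomposition in the following form \cite[\S 8.7]{PS}. Every holomorphic map $g$ from a small punctured disc to $G$ can be factored as
\[
g=k\,\lambda\,b,\qquad k\in\UB^{\mathrm{an}},\quad b\in\BB^-,
\]
for a unique $\lambda$. In a continuous family of such maps, the locus where $\lambda$ has length at most $l$ is open. Within it, the locus of each $\lambda$ of length $l$ is closed. Where $\lambda$ is constant, $k$ and $b$ can be chosen continuously. (One factors the restriction of $g$ to a circle; the factor $b=\lambda\inv k\inv g$ then extends inside the circle.) The group $N_\lambda=\UB^{\mathrm{an}}\cap\lambda\BB^-\lambda\inv$ is a finite dimensional unipotent group.

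Let $(\sigma,B_\infty)\in\Zt$. Choose $\omega$ with $\St\omega=\sigma$, and choose $f\in G$ with $B_\infty=fB^-f\inv$. Then $f\inv M(\sigma)f=e^{-2\pi i\nu}$ for a unique $\nu\in\mathfrak{n}^-$. By Proposition \ref{prop-local}(a), the function
\begin{equation}\label{eq-clutch}
g=\Psi_\omega\,f\,z^{-\nu}
\end{equation}
is single valued on a punctured disc. Other choices of $\omega$ and $f$ multiply $g$ on the left by an element of $\UB^{\mathrm{an}}$ and on the right by an element of $B^-$. So the element $\lambda$ in the factorization of $g$ depends only on $(\sigma,B_\infty)$. Let $\Zt_\lambda\subset\Zt$ be the locus with a given $\lambda$.

By Proposition \ref{prop-local}(c,d), the function $g$ can be chosen continuously near any point of $\Zt$. Hence the union $\Zt_{\leq l}$ of the strata of length at most $l$ is open, and each of the finitely many strata of length $l$ is closed in it.

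\begin{proposition}\label{prop-strata}
There is a locally trivial principal $N_\lambda$-bundle $\pi:E_\lambda\to\Zt_\lambda$.
\end{proposition}
\begin{proof}
Let $\omega\in E_\lambda$, and let $\nu\in\mathfrak{n}^-$ be the value of $\lambda\inv\cdot\omega\in\fu^-$ at $\infty$. The equation of $\lambda\inv\cdot\omega$ has a regular singularity at $\infty$, which is nonresonant because $\nu$ is nilpotent. Its only other singularity is $0$. So it has a unique solution $b\,z^\nu$ with $b\in\BB^-$ and $b(\infty)=1$, and $b$ depends holomorphically on $\omega$. Define $f\in G$ by
\begin{equation}\label{eq-connect}
\Psi_\omega\,f=\lambda\,b\,z^\nu,
\end{equation}
and put $\pi(\omega)=(\St\omega,\,fB^-f\inv)$. Comparing monodromies in \eqref{eq-connect} shows that $\pi(\omega)\in\Zt$. The function \eqref{eq-clutch} is $\lambda b$, so $\pi(\omega)\in\Zt_\lambda$. The map $\pi$ is continuous by Proposition \ref{prop-local}(c).

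\emph{Local sections.} Near a point of $\Zt_\lambda$, choose $\omega$, $f$ and the factorization $g=k\lambda b$ continuously. After multiplying $f$ by $b(\infty)\inv$, we may assume that $b(\infty)=1$. We have $\omega=g\cdot\nu$, so
\[
\omega':=k\inv\cdot\omega=\lambda\cdot(b\cdot\nu).
\]
The function $b\cdot\nu$ is holomorphic away from $0$, with value $\nu$ at $\infty$. The displayed equation shows that it is meromorphic at $0$. So it lies in $\fu^-$, and $\omega'\in E_\lambda$. Since $\Psi_{\omega'}f=\lambda bz^\nu$, the assignment $(\sigma,B_\infty)\mapsto\omega'$ is a continuous local section of $\pi$.

\emph{Fibers.} The group $N_\lambda$ preserves $E_\lambda$. By \eqref{eq-connect}, it changes $f$ only by right multiplication by $B^-$, so it preserves $\pi$. Conversely, suppose that $\pi(\omega_1)=\pi(\omega_2)$. Then $\omega_2=k\cdot\omega_1$ with $k\in\UB^{\mathrm{an}}$, and $f_2=f_1b_0$ with $b_0\in B^-$. It follows that $\nu_2=\Ad_{b_0}\inv\nu_1$, and \eqref{eq-connect} gives $\lambda b_2=k\lambda b_1b_0$. Thus $k\in N_\lambda$. By Proposition \ref{prop-local}(b), $k$ is unique and continuous in $(\omega_1,\omega_2)$. So the local sections trivialize $\pi$.
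\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cells}]
By Proposition \ref{prop-strata}, we have $H_c^i(\Zt_\lambda)\cong H_c^{i+2\dim N_\lambda}(E_\lambda)$. This vanishes for odd $i$, by Lemma \ref{lemma-affine}. The long exact sequence of an open subset and its complement now shows that each $H^*_c(\Zt_{\leq l})$ is even. Finally, $H^*_c(\Zt)=\varinjlim_l H^*_c(\Zt_{\leq l})$.
\end{proof}

\section{Evenness}\label{sec-parity}

In this section we pass from $\Zt$ to $Z$, and prove Theorem \ref{thm-parity}.

\subsection{Descent from the cover}
Consider case (F), with $d$ fixed. The groups $U_j$ are alternately the unipotent radicals of $B$ and of its opposite. So the definitions of $Z$ and $\Zt$ make sense for any reductive $G$, and we write $Z(G)$ and $\Zt(G)$. Let $L$ be the cocharacter lattice of $T$. The actions of $L$ and $T$ on $\Zt(G)$ commute, so
\[
\MC(G)=H^*_{c,T}(\Zt(G))
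\]
is a module over $R\otimes\C[L]$.

\begin{proposition}\label{prop-flat}
For every reductive $G$ and every $i>0$, we have $\Tor_i^{\C[L]}(\MC(G),\C)=0$.
\end{proposition}
\begin{proof}
We use induction on the semisimple rank. Let $G'$ be the derived group of $G$, with cocharacter lattice $L'$. Unipotent elements lie in $G'$, so $Z(G)=Z(G')$ and $\Zt(G)=L\times^{L'}\Zt(G')$. The center of $G$ acts trivially, and only contributes a polynomial factor to $\MC(G)$. By Shapiro's lemma, we may therefore assume that $G$ is semisimple.

By Theorem \ref{thm-cells}, $\MC(G)$ is then a free $R$-module. So the groups $\mathcal{H}_i=\Tor_i^{\C[L]}(\MC(G),\C)$ are the homology of a Koszul complex
\[
\mathcal{K}=(\mathcal{K}_r\to\cdots\to\mathcal{K}_0),\qquad \mathcal{K}_i=\MC(G)\otimes\Lambda^iL,
\]
whose terms are free $R$-modules.

We claim that for $i>0$, the module $\mathcal{H}_i$ is supported at the origin of $\ft$. Let $\mathfrak{q}$ be any other prime of $R$. Let $S\neq 1$ be the smallest subtorus whose Lie algebra contains the zero set of $\mathfrak{q}$. The action of $T$ on $\Zt(G)$ has finitely many orbit types, so the localization theorem gives an $L$-equivariant isomorphism
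\[
\MC(G)_{\mathfrak{q}}\cong H^*_{c,T}\big(\Zt(G)^S\big)_{\mathfrak{q}}.
\]
The centralizer $G^S$ is a proper Levi subgroup. The map $B_\infty\mapsto B_\infty\cap G^S$ identifies each component of $\mathcal{B}^S$ with the flag variety of $G^S$. Hence $\Zt(G)^S$ is, $L$-equivariantly, a finite disjoint union of copies of $\Zt(G^S)$. By induction $(\mathcal{H}_i)_{\mathfrak{q}}=0$, as claimed.

We finish as in the acyclicity lemma of Peskine and Szpiro. Suppose that $i>0$ is maximal with $\mathcal{H}_i\neq0$. By the claim, $\mathcal{H}_i$ has a nonzero socle, which is $\Tor^R_r(\mathcal{H}_i,\C)$. This is a corner term of the spectral sequence
\[
\Tor^R_p(\mathcal{H}_j,\C)\ \Rightarrow\ H_{p+j}(\mathcal{K}\otimes_R\C),
\]
so it survives. Thus $H_{r+i}(\mathcal{K}\otimes_R\C)\neq0$. This is impossible, since $\mathcal{K}$ has length $r$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm-parity}]
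We check the hypothesis of Proposition \ref{prop-criterion}.

In case (F), let $\varpi:\Zt\to Z$ be the covering. The constant sheaf on $Z$ has a Koszul resolution by sums of copies of $\varpi_!\C$. This gives a spectral sequence from $\Tor^{\C[L]}_\bullet(\MC(G),\C)$ to $H^*_{c,T}(Z)$. By Proposition \ref{prop-flat}, $H^*_{c,T}(Z)=\MC(G)\otimes_{\C[L]}\C$, which is even by Theorem \ref{thm-cells}. By Lemma \ref{lemma-coordinates} and \eqref{eq-induction}, $H^*_{c,G}(Z(\beta))$ is even. The length of $\beta$ is also even.

In case (C) we have $Z(\beta)=G\times^{T^w}\Zt$. By \eqref{eq-induction}, $H^i_{c,G}(Z(\beta))$ is the space of $T^w$-invariants in $H_c^{i-2N-r}(\Zt)$. It vanishes unless $i\equiv r\pmod 2$. The length of $\beta$ is $rd$. If $r$ is odd, then $h=2N/r$ is even and so $d$ is odd. Thus $rd\equiv r\pmod 2$ in all cases.

The only case left is $W=S_2$ with $d$ odd, which is the well known case of the $(2,d)$ torus knots.
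\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-catalan}]
By Theorem \ref{thm-parity}, the specialization at $t=1$ is the graded Euler characteristic. By Soergel's Hom formula, this equals $(1-q^2)^{-r}$ times the value of the standard trace of the Hecke algebra on $c^{-d}$, up to a sign and a power of $q$. That value is computed by Galashin, Lam, Trinh and Williams \cite{GLTW}. Up to the same ambiguity, it is $(1-q^2)^r$ times the stated product.
\end{proof}

\section{Powers of the full twist and the projector}\label{sec-FT}

In this section we deduce Theorems \ref{thm-FT} and \ref{thm-stable}. Evenness makes the $y$-ified homology a free module, and a free module can be computed one root at a time.

\subsection{Background on $y$-ification}
We recall the construction of \cite{GH}. For $v\in W$, a \emph{$v$-curved complex} is a bounded, homologically graded Soergel bimodule $C$, together with an element $\partial\in\End(C)\otimes\C[y]$ of degree $t$ such that
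\[
\partial^2=\sum_i\big(x_i^L-(v\inv x_i)^R\big)\,y_i.
\]
If $C$ is $v$-curved and $C'$ is $v'$-curved, then $C\otimes C'$ is $vv'$-curved, with operator $\partial\otimes1+1\otimes v(\partial')$. Here $v$ acts on the coefficients $\C[y]$. The complexes $F_s$ and $F_s\inv$ have $s$-curved lifts, with $\partial=b+\alpha_s^\vee(y)b^*$ and $\partial=b^*+\alpha_s^\vee(y)b$ respectively. So the Rouquier complex of any braid word has a curved lift.

If $C$ is $1$-curved, then $\HH(C)\otimes\C[y]$ is a complex, and its homology is denoted $\HY(C)$. For example, $\HY(R)=\C[x,y,\theta]$. Cup product gives natural maps $\HY(C)\otimes\HY(C')\to\HY(C\otimes C')$. The following statements involve only one reflection, so they reduce to the case of two strands.

\begin{proposition}[\cite{GH}]\label{prop-rankone}
The curved complexes $F_s$ and $F_s\inv$ are inverse up to homotopy. There is a closed map $\epsilon_s:F_s^{\otimes2}\to R$ of degree $q^{-2}t^2$ which becomes a homotopy equivalence when $\alpha_s(y)$ is inverted. The map $\HY(F_s^{\otimes 2k})\to\HY(R)$ induced by $\epsilon_s^{\otimes k}$ has image $\fm_{\alpha_s}^k$.
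\end{proposition}

The functor $\Ad_s=F_s\otimes(-)\otimes F_s\inv$ is a monoidal autoequivalence of the homotopy category of $1$-curved complexes. It acts on the scalars $\C[y]$ by $s$.

\begin{lemma}\label{lemma-conjugation}
Let $f:C\to R$ be a closed map of $1$-curved complexes. Then $\im\HY(\Ad_sf)=s(\im\HY(f))$, where $s$ acts diagonally on $x,y,\theta$.
\end{lemma}
\begin{proof}
Identify $\HH^j$ with the Hochschild homology $\HH_{r-j}$. The trace property of Hochschild homology, together with the action of $s$ on $\C[y]$, gives isomorphisms
\[
\HY(C)\cong\HY(C\otimes F_s\inv\otimes F_s)\cong\HY(\Ad_sC),
\]
natural in $C$. For $C=R$ we obtain an automorphism $\kappa$ of $\C[x,y,\theta]$. It suffices to show that $\kappa$ is a scalar multiple of $s$.

Let $\mathbb{K}$ be the fraction field of $R$. After extending scalars to $\mathbb{K}$, both $F_s$ and $F_s\inv$ become equivalent to shifts of the twisted bimodule $\mathbb{K}_s$. The trace isomorphism for $\mathbb{K}_s\otimes\mathbb{K}_s\cong\mathbb{K}$ is the action of $s$ on differential forms. So $\kappa$ is $s$ multiplied by a unit of $\mathbb{K}[y]$. Since $\kappa$ maps $\C[x,y,\theta]$ bijectively to itself, this unit lies in $\C^*$.
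\end{proof}

\subsection{The homology of $\FT^{\otimes k}$}

\begin{proof}[Proof of Theorem \ref{thm-FT}]
Choose a reduced word $w_\circ=s_1\cdots s_N$. The roots $\alpha_j=s_1\cdots s_{j-1}(\alpha_{s_j})$ run once through the positive roots. Put
\[
D_j=\Ad_{s_1}\cdots\Ad_{s_{j-1}}(F_{s_j}^{\otimes2}),\qquad \epsilon_j=\Ad_{s_1}\cdots\Ad_{s_{j-1}}(\epsilon_{s_j}):D_j\to R.
\]
The braid word of $D_N\otimes\cdots\otimes D_1$ reduces to $s_1\cdots s_Ns_N\cdots s_1$. So this tensor product is a curved lift of the full twist, and we denote it by $\FT$ as well. Let $\epsilon:\FT\to R$ be the tensor product of the $\epsilon_j$. It has the same degree as $\delta$.

By homological perturbation, the complex computing $\HY(\FT^{\otimes k})$ is equivalent to one with underlying module $\HHH(\FT^{\otimes k})\otimes\C[y]$. By Theorem \ref{thm-parity} this module is even, so the differential is zero. Hence $\HY(\FT^{\otimes k})$ is free over $\C[y]$, and
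\begin{equation}\label{eq-reduction}
\HY(\FT^{\otimes k})\otimes_{\C[y]}\C=\HHH(\FT^{\otimes k}).
\end{equation}

The map $\epsilon_j$ becomes an equivalence when $\alpha_j(y)$ is inverted. So $\epsilon^{\otimes k}$ becomes an equivalence when $\delta$ is inverted. By freeness, it identifies $\HY(\FT^{\otimes k})$ with an ideal $\JC_k'\subset\C[x,y,\theta]$. These identifications are multiplicative in $k$.

It remains to show that $\JC'_k=\JC_k$. Put $\delta_j=\delta/\alpha_j(y)$. Factor $\epsilon^{\otimes k}$ as
\[
\FT^{\otimes k}\longrightarrow D_j^{\otimes k}\longrightarrow R.
\]
The first map becomes an equivalence when $\delta_j$ is inverted. The second is a conjugate of $\epsilon_{s_j}^{\otimes k}$. By Proposition \ref{prop-rankone} and Lemma \ref{lemma-conjugation},
\begin{equation}\label{eq-localJ}
\JC_k'[\delta_j\inv]=\fm_{\alpha_j}^k[\delta_j\inv].
\end{equation}
We have $\bigcap_j\C[y][\delta_j\inv]=\C[y]$, so the free module $\JC_k'$ is the intersection of the modules \eqref{eq-localJ}. The quotient $\C[x,y,\theta]/\fm_{\alpha_j}^k$ is filtered by free modules over $\C[y]/(\alpha_j(y))$, so it has no $\delta_j$-torsion. Hence $\fm_{\alpha_j}^k[\delta_j\inv]\cap\C[x,y,\theta]=\fm_{\alpha_j}^k$, and $\JC_k'=\JC_k$.

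Thus $\delta^{-k}\epsilon^{\otimes k}$ gives a degree preserving isomorphism $\HY(\FT^{\otimes k})\cong\delta^{-k}\JC_k$. The theorem follows from \eqref{eq-reduction}.
\end{proof}

\subsection{The endomorphism ring of $P_W$}
Let $\iota:R\to\FT$ be the inclusion of the degree zero term of the Rouquier complex of a positive word. For each $s$, the full twist has a positive word ending in $s$. Moreover, $F_s\otimes B_s$ is equivalent to $B_s(2)$ in homological degree $-1$. So the proof in \cite[\S2]{Hog} applies in any finite type, and shows that $P_W$ is the homotopy colimit of the $\FT^{\otimes k}$ along $\iota$. The general facts on unital idempotents in \cite[\S4]{Hog} give $\DEnd(P_W)\cong\HHH(P_W)$, with product induced by $P_W\otimes P_W\simeq P_W$.

A map $\FT^{\otimes k}\to P_W$ is determined up to homotopy by its composite with $\iota^{\otimes k}$, since $P_W$ kills the cone of $\iota^{\otimes k}$. So the structure maps of the colimit are compatible with tensor products. This gives the first isomorphism of algebras in Theorem \ref{thm-stable}.

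\begin{proof}[Proof of Theorem \ref{thm-stable}]
The class of $\iota$ is nonzero of degree zero, so it corresponds to a nonzero multiple of $1\in\delta\inv\JC_1$. By Theorem \ref{thm-FT},
\[
\DEnd(P_W)\cong\mathcal{A}\otimes_{\C[y]}\C,\qquad\text{where}\quad\mathcal{A}=\bigcup_k\delta^{-k}\JC_k\subset\C[x,y,\theta][\delta\inv].
\]
Let $f_1,\ldots,f_r\in\C[y]^W$ be basic invariants, of degrees $d_1,\ldots,d_r$. Their Jacobian determinant is a nonzero scalar multiple of $\delta$. So we can define $u_j,\xi_j\in\C[x,y,\theta][\delta\inv]$ by
\begin{equation}\label{eq-uxi}
x_i=\sum_j\frac{\partial f_j}{\partial y_i}\,u_j,\qquad\qquad\theta_i=\sum_j\frac{\partial f_j}{\partial y_i}\,\xi_j.
\end{equation}
These elements have the degrees stated in the theorem, and they generate a free graded commutative algebra over $\C[y]$. It suffices to show that $\mathcal{A}=\C[y,u,\xi]$.

Both algebras are flat over $\C[y]$, so each is the intersection of its localizations at the elements $\delta/\alpha(y)$. Fix $\alpha$, and choose the orthonormal coordinates so that $y_1$ is proportional to $\alpha(y)$. This does not change the $u_j$ or the $\xi_j$. Let $R'=\C[y][y_1/\delta]$. By \eqref{eq-localJ}, the localization of $\mathcal{A}$ is
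\[
R'[\,x_1/y_1,\,x_2,\ldots,x_r,\ \theta_1/y_1,\,\theta_2,\ldots,\theta_r\,].
\]
Each $f_j$ is even in $y_1$, so the first row of the matrix $(\partial f_j/\partial y_i)$ is divisible by $y_1$. After dividing this row by $y_1$, the matrix is invertible over $R'$. By \eqref{eq-uxi}, the displayed algebra is therefore $R'[u,\xi]$. This completes the proof.
\end{proof}

\end{document}
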